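\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\descent}{\mathsf{Descent}}
\newcommand{\balance}{\mathsf{Balance}}
\newcommand{\tr}{^{\mathsf T}}

\title{A Short Proof of a $4/13$ Guarantee\\
for Approximate Nash Equilibria in Bimatrix Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Li and Li recently showed that an $(r_*+\delta)$-approximate Nash
equilibrium of a bimatrix game, with $r_*\approx0.30954$, can be found
in deterministic polynomial time. Their proof is long and computer
assisted. We give a short proof that can be checked by hand and yields
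the smaller constant $4/13\approx0.30769$. The main idea is to run
local search on a different objective: a sum of duality gaps of
zero-sum games interpolating between the two payoff matrices, minus the
social welfare. The analysis then reduces to one telescoping sum.
A short appendix lowers the constant to $44/147<0.3$, which answers a
question of Li and Li.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

Every finite game has a \emph{Nash equilibrium}~\cite{nash}, but finding
one is $\mathsf{PPAD}$-complete already for two
players~\cite{dgp,cdt}. This has directed attention to
\emph{$\epsilon$-approximate Nash equilibria} ($\epsilon$-NE): profiles
of a game with payoffs in $[0,1]$ at which no deviation gains more than
$\epsilon$. For fixed $\epsilon>0$, one can be found in quasi-polynomial
time~\cite{lmm}. The exponential-time hypothesis for $\mathsf{PPAD}$
rules out polynomial time for some constant
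$\epsilon>0$~\cite{rubinstein}. The threshold for polynomial time is
not known.

For bimatrix games, the polynomial-time guarantee fell from
$3/4$~\cite{kps} to $1/2$~\cite{dmpnote}, $0.382+\delta$~\cite{dmp} and
$0.364$~\cite{bbm}, where $\delta>0$ is arbitrary. Tsaknakis and
Spirakis~\cite{ts} reached $0.3393+\delta$ by a descent on the maximum
regret. Deligkas, Fasoulakis, and Markakis~\cite{dfm} obtained
$1/3+\delta$ from the same descent.

Li and Li~\cite{lili} went substantially below $1/3$. Their main theorem
gives the guarantee $r_*+\delta$ for an algebraic number $r_*$ with
$0.30953996<r_*<0.30953997$. They keep the descent of~\cite{ts} and add
several mixing operations. The analysis leads to a nonlinear system in
five dual weights, whose infeasibility is established with 29 machine
verification units and subdivision certificates with almost $30{,}000$
leaves. We know of no other proof. For the special case of symmetric
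games, Soleymani, Jaillet, and Farina~\cite{sjf} obtain
$1-1/\sqrt2+\delta$ by a different method.

In this paper, we give a short proof of the following statement. Since
$4/13<0.3077<r_*$, it implies the main theorem of~\cite{lili}.

\begin{theorem}
\label{thm:main}
For every bimatrix game with rational payoffs in $[0,1]$ and every
rational $\delta>0$, a $(4/13+\delta)$-NE can be computed
deterministically in time polynomial in the input length and $1/\delta$.
\end{theorem}

Our algorithm differs from that of~\cite{lili} in the function it
descends on. We replace the regret by a potential that can be minimized
in either player's strategy by one linear program (LP), and alternate
between the two LPs. When neither makes progress, either the current
profile or a profile formed from the dual solutions has regrets
\emph{summing} to at most about $4/9$. Mixing with a best response turns
this into a maximum regret of about $4/13$. The proof uses no result
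beyond linear programming.

Li and Li ask whether a constant below $0.3$ is
achievable~\cite[Section~6]{lili}. One more candidate profile suffices,
since $44/147\approx0.29932$.

\begin{theorem}
\label{thm:refined}
Theorem~\ref{thm:main} holds with $44/147$ in place of $4/13$.
\end{theorem}

This refinement is proved in Appendix~\ref{app:refined} and is not
needed for Theorem~\ref{thm:main}.

\paragraph{Sources of the ideas.}
Tsaknakis and Spirakis~\cite{ts} introduced the plan that we follow:
descend to a stationary point, substitute the dual strategies into the
stationarity inequalities, and use these strategies as further
candidates. The auxiliary zero-sum game $R-C$ and the final mixing with
a best response appear in the work of Bosse, Byrka, and
Markakis~\cite{bbm}. Minimizing the sum of the regrets as a bilinear
program goes back to Mangasarian and Stone~\cite{ms}, and alternating
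LPs are a standard method for such programs~\cite{konno}. Descending on
a function other than the true objective is known as
\emph{non-oblivious local search}~\cite{kmsv}. Filmus and Ward~\cite{fw}
used it for submodular maximization, with a potential that averages a
family of related functions. To our knowledge, the potential below and
its analysis are new.

\section{Preliminaries}
\label{sec:preliminaries}

A bimatrix game is a pair $R,C\in[0,1]^{n_1\times n_2}$. Mixed strategies
of the row and column players are probability vectors
$x\in\Delta_{n_1}$ and $y\in\Delta_{n_2}$. The \emph{payoffs} and the
\emph{welfare} of the profile $(x,y)$ are
\[
 u_1(x,y)=x\tr Ry,\qquad u_2(x,y)=x\tr Cy,\qquad w=u_1+u_2.
\]
The best-response payoffs are $B_1(y)=\max_i(Ry)_i$ and
$B_2(x)=\max_j(x\tr C)_j$, and the \emph{regrets} are
\[
 f_1(x,y)=B_1(y)-u_1(x,y),\qquad f_2(x,y)=B_2(x)-u_2(x,y).
\]
Both lie in $[0,1]$ and are convex in each strategy separately. We write
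\[
 f=\max\{f_1,f_2\},\qquad g=f_1+f_2,
\]
so that $(x,y)$ is an $\epsilon$-NE exactly when $f(x,y)\le\epsilon$.
Let $J$ be the all-ones matrix. Since $B_1,B_2\le1$,
\begin{equation}
 f_1(x,y)\le x\tr(J-R)y,\qquad f_2(x,y)\le x\tr(J-C)y,
 \label{eq:shortfall}
\end{equation}
and the matrices $J-R$ and $J-C$ are nonnegative.

Inequalities between vectors are coordinatewise, and
$t_+=\max\{t,0\}$. An argument \emph{by symmetry} means that the players
are exchanged, that is, $(R,C)$ is replaced by $(C\tr,R\tr)$.

We use the following standard facts~\cite{schrijver}. If a rational LP
has a finite optimum and its feasible region has a vertex, then an
optimal vertex and an optimal dual solution can be computed in
polynomial time, and their objective values are equal. The encoding
length of every vertex is polynomial in that of the constraints.

\section{The algorithm}
\label{sec:algorithm}

We first define the potential. We then describe two operations,
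$\descent$ and $\balance$, and combine them.

\subsection{The potential}
\label{sec:potential}

Fix an even integer $N\ge2$. Sums over $k$ run from $0$ to $N$ unless
stated otherwise. Put
\[
 M=\sum_kk=\frac{N(N+1)}2,\qquad
 R_k=kR-(N-k)C,\qquad C_k=kC-(N-k)R.
\]
As $k$ decreases from $N$ to $0$, a player with payoff matrix $R_k$ or
$C_k$ cares less about her own payoff and more about lowering her
opponent's. Define
\begin{equation}
 \begin{gathered}
 H_1(y)=\frac1M\sum_k\max_i\,(R_ky)_i,\qquad
 H_2(x)=\frac1M\sum_k\max_j\,(x\tr C_k)_j,\\
 \Phi(x,y)=H_1(y)+H_2(x)-w(x,y).
 \end{gathered}
 \label{eq:potential}
\end{equation}
For comparison, $g(x,y)=B_1(y)+B_2(x)-w(x,y)$.

Since $C_{N-k}=-R_k$, we have
\[
 H_1(y)+H_2(x)=\frac1M\sum_k
 \Bigl[\max_i\,(R_ky)_i-\min_j\,(x\tr R_k)_j\Bigr].
\]
Each bracket is the duality gap of $(x,y)$ in the zero-sum game $R_k$,
and so is nonnegative. The entries of $R_k$ and $C_k$ are at most $k$,
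so $H_1,H_2\le1$. As $0\le w\le2$, it follows that
\begin{equation}
 -2\le\Phi(x,y)\le2.
 \label{eq:range}
\end{equation}

\subsection{\texorpdfstring{$\descent$}{Descent} and its dual strategies}
\label{sec:descent}

For fixed $x$, minimizing $\Phi(x,\cdot)$ amounts to solving the LP
\begin{equation}
 \begin{aligned}
 \operatorname*{minimize}_{y',\,t_0,\dots,t_N}\quad
   &\frac1M\sum_kt_k-w(x,y')\\
 \text{subject to}\quad
   &R_ky'\le t_k\mathbf 1\quad(0\le k\le N),\qquad y'\in\Delta_{n_2}.
 \end{aligned}
 \label{eq:lp}
\end{equation}
Attach a nonnegative multiplier vector $x_k/M$ to the $k$th block of
constraints. Since $t_k$ is a free variable, the entries of $x_k$ must
sum to one. The dual LP is therefore
\begin{equation}
 \max_{x_0,\dots,x_N\in\Delta_{n_1}}\ \min_{y'\in\Delta_{n_2}}
 \Bigl[\frac1M\sum_kx_k\tr R_ky'-w(x,y')\Bigr].
 \label{eq:dual}
\end{equation}
For fixed $y$, a symmetric LP minimizes $\Phi(\cdot,y)$ and has dual
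strategies $y_0,\dots,y_N\in\Delta_{n_2}$.

The operation $\descent(N,\varepsilon)$, for rational $\varepsilon>0$,
starts from a pure profile $(x,y)$ and repeats the following round.
It finds an optimal vertex of each of the two LPs. If one of them lowers
$\Phi$ by more than $\varepsilon$, it replaces that one strategy and
continues. Otherwise it returns $(x,y)$ together with optimal dual
solutions $(x_k)$ and $(y_k)$.

\begin{lemma}[Stationarity]
\label{lem:descent}
$\descent(N,\varepsilon)$ runs in time polynomial in the input length,
$N$, and $1/\varepsilon$. Its output satisfies
\begin{align}
 \forall y'\in\Delta_{n_2},\quad
 \frac1M\sum_kx_k\tr R_ky'&\ge H_1(y)+w(x,y')-w(x,y)-\varepsilon,
 \label{eq:stat-row}\\
 \forall x'\in\Delta_{n_1},\quad
 \frac1M\sum_k(x')\tr C_ky_k&\ge H_2(x)+w(x',y)-w(x,y)-\varepsilon.
 \label{eq:stat-col}
\end{align}
\end{lemma}
\begin{proof}
By~\eqref{eq:range}, there are at most $4/\varepsilon$ replacements.
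The feasible region of~\eqref{eq:lp} contains no line, so it has a
vertex. It does not depend on $x$, so the encoding length of its
vertices has a polynomial bound that is independent of the round. The
same holds for the other LP. This proves the running time.

At termination, the optimal value of~\eqref{eq:lp} is at least
$H_1(y)-w(x,y)-\varepsilon$. It equals the value of~\eqref{eq:dual},
which gives~\eqref{eq:stat-row}. Inequality~\eqref{eq:stat-col} follows
by symmetry.
\end{proof}

\subsection{\texorpdfstring{$\balance$}{Balance}}
\label{sec:balance}

This operation converts a bound on the sum of the regrets into a better
bound on their maximum. Given any profile $(x,y)$, suppose by symmetry
that $d=f_2(x,y)-f_1(x,y)\ge0$. Let $y^+$ be a pure best response to
$x$, and set
\[
 \balance(x,y)=\Bigl(x,\ \frac{y+d\,y^+}{1+d}\Bigr).
\]

\begin{lemma}[Balancing the regrets]
\label{lem:balance}
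Let $0\le\kappa\le1$. If the regrets at $(x,y)$ satisfy
\[
 \max\{f_1,f_2\}+\kappa\min\{f_1,f_2\}\le\kappa,
\]
and in particular if $g(x,y)\le\kappa$, then
$f(\balance(x,y))\le\kappa/(1+\kappa)$.
\end{lemma}
\begin{proof}
Write $f_1\le f_2$ for the regrets at $(x,y)$. At $(x,y^+)$ the row
regret is at most one and the column regret is zero. By convexity, both
regrets at $\balance(x,y)$ are at most $(f_1+d)/(1+d)=f_2/(1+d)$.
The inequality $(1+\kappa)f_2\le\kappa(1+d)$ is a rearrangement of the
hypothesis $f_2+\kappa f_1\le\kappa$.
\end{proof}

\subsection{Complete algorithm}
\label{sec:complete}

Algorithm~\ref{alg:main} compares two candidates. One comes from the
stationary profile. The other comes from the dual strategies with
$k>N/2$. We may assume $\delta\le1$. The running time is polynomial in
the input length and $1/\delta$ by Lemma~\ref{lem:descent}.

\begin{algorithm}[htbp]
\caption{A $(4/13+\delta)$-NE algorithm}
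\label{alg:main}
\begin{algorithmic}[1]
 \Require A bimatrix game with rational payoffs and a rational
          $\delta\in(0,1]$.
 \State $N=2\lceil1/\delta\rceil$, \quad $\varepsilon=1/(2(N+1)^2)$
 \State $\bigl(x,y,(x_k),(y_k)\bigr)=\descent(N,\varepsilon)$
 \State $\displaystyle
        \bar x=\frac{\sum_k(2k-N)_+\,x_k}{\sum_k(2k-N)_+},\qquad
        \bar y=\frac{\sum_k(2k-N)_+\,y_k}{\sum_k(2k-N)_+}$
 \State \Return whichever of $\balance(x,y)$ and
        $\balance(\bar x,\bar y)$ has smaller $f$
\end{algorithmic}
\end{algorithm}

\section{Approximation analysis}
\label{sec:analysis}

Fix an execution of Algorithm~\ref{alg:main}. We will substitute the
mixed strategies
\[
 X=\frac1M\sum_kk\,x_k,\qquad Y=\frac1M\sum_kk\,y_k
\]
into the two stationarity inequalities and add them. The right sides
telescope to about $2g(x,y)$. On the left sides, about half of the
payoff terms cancel.

\subsection{Recovering the best-response payoffs}
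\label{sec:telescoping}

The potential was chosen to make the following lemma true.

\begin{lemma}[Telescoping]
\label{lem:telescoping}
We have
\[
 H_1(y)+w(X,y)\ge2B_1(y)-N\varepsilon,\qquad
 H_2(x)+w(x,Y)\ge2B_2(x)-N\varepsilon.
\]
\end{lemma}
\begin{proof}
Let $a_k=\max_i(R_ky)_i$ and $\varepsilon_k=a_k-x_k\tr R_ky\ge0$.
Taking $y'=y$ in~\eqref{eq:stat-row} gives
$\sum_k\varepsilon_k\le M\varepsilon$. For $k\ge1$ we have
$R_k-R_{k-1}=R+C$, and hence
\[
 w(x_k,y)=x_k\tr R_ky-x_k\tr R_{k-1}y\ge a_k-\varepsilon_k-a_{k-1}.
\]
Therefore
\begin{align*}
 M\bigl[H_1(y)+w(X,y)\bigr]
 &=a_0+\sum_{k=1}^N\bigl[a_k+k\,w(x_k,y)\bigr]\\
 &\ge a_0+\sum_{k=1}^N\bigl[(k+1)a_k-k\,a_{k-1}\bigr]
      -\sum_{k=1}^Nk\,\varepsilon_k\\
 &\ge(N+1)a_N-NM\varepsilon.
\end{align*}
Since $R_N=NR$, we have $(N+1)a_N=2MB_1(y)$. Dividing by $M$ proves the
first inequality. The second follows by symmetry.
\end{proof}

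\subsection{Adding the stationarity inequalities}
\label{sec:adding}

Summing the even numbers $2,4,\dots,N$ gives
\begin{equation}
 \theta:=\frac1M\sum_k(2k-N)_+=\frac12+\frac1{2(N+1)}.
 \label{eq:theta}
\end{equation}
Since $(2k-N)_+\le k$, the definitions of $\bar x$ and $\bar y$ imply
\begin{equation}
 \theta\bar x\le X,\qquad\theta\bar y\le Y.
 \label{eq:domination}
\end{equation}
Define the two nonnegative payoff shortfalls
\[
 D_1=1-u_1(X,\bar y)=X\tr(J-R)\bar y,\qquad
 D_2=1-u_2(\bar x,Y)=\bar x\tr(J-C)Y.
\]
They must be small whenever the stationary profile has large regrets.

\begin{proposition}[Main inequality]
\label{prop:main}
$4g(x,y)+D_1+D_2\le2(1+\delta)$.
\end{proposition}
\begin{proof}
Add~\eqref{eq:stat-row} at $y'=Y$ to~\eqref{eq:stat-col} at $x'=X$, and
call the resulting left side $L$. By Lemma~\ref{lem:telescoping} and the
choice of $\varepsilon$,
\begin{equation}
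 \begin{aligned}
 L&\ge\bigl[H_1(y)+w(X,y)\bigr]+\bigl[H_2(x)+w(x,Y)\bigr]
       -2w(x,y)-2\varepsilon\\
  &\ge2g(x,y)-2(N+1)\varepsilon=2g(x,y)-\frac1{N+1}.
 \end{aligned}
 \label{eq:lower}
\end{equation}
Expanding $R_k$ and $C_k$ gives
\[
 L=u_1(X,Y)+u_2(X,Y)
   -\frac1M\sum_k(N-k)\bigl[u_2(x_k,Y)+u_1(X,y_k)\bigr].
\]
Substitute $u_1(X,Y)=\frac1M\sum_kk\,u_1(X,y_k)$ and
$u_2(X,Y)=\frac1M\sum_kk\,u_2(x_k,Y)$. Payoffs are nonnegative, so
dropping the terms with $2k<N$ gives
\begin{equation}
 \begin{aligned}
 L&=\frac1M\sum_k(2k-N)\bigl[u_1(X,y_k)+u_2(x_k,Y)\bigr]\\
  &\le\theta\bigl[u_1(X,\bar y)+u_2(\bar x,Y)\bigr]
   =\theta\,(2-D_1-D_2)
   \le1+\frac1{N+1}-\frac{D_1+D_2}2,
 \end{aligned}
 \label{eq:upper}
\end{equation}
where the last step uses~\eqref{eq:theta}. Combining~\eqref{eq:lower}
and~\eqref{eq:upper} yields $4g(x,y)+D_1+D_2\le2+4/(N+1)$. Finally,
$2/(N+1)\le\delta$.
\end{proof}

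\subsection{Deriving the guarantee}
\label{sec:guarantee}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By~\eqref{eq:theta} and~\eqref{eq:domination}, we have $\bar x\le2X$ and
$\bar y\le2Y$. Hence~\eqref{eq:shortfall} gives
\[
 f_1(\bar x,\bar y)\le2X\tr(J-R)\bar y=2D_1,\qquad
 f_2(\bar x,\bar y)\le2\bar x\tr(J-C)Y=2D_2.
\]
Proposition~\ref{prop:main} now implies
\[
 8g(x,y)+g(\bar x,\bar y)\le4(1+\delta).
\]
One of the two profiles therefore has
$g\le\kappa:=\frac49(1+\delta)<1$. By Lemma~\ref{lem:balance}, the
output has maximum regret at most
\[
 \frac{\kappa}{1+\kappa}\le\frac{\kappa}{1+4/9}
 =\frac4{13}(1+\delta)\le\frac4{13}+\delta.
\]
The running time was bounded in Section~\ref{sec:complete}.
\end{proof}

\section{Discussion}
\label{sec:discussion}

In~\cite{ts,dfm,lili}, the descent is fixed and the improvements come
from the strategies constructed after it. Here most of the gain comes
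from the descent itself. Proposition~\ref{prop:main} shows that every
output of $\descent$ has $g(x,y)\le(1+\delta)/2$. Thus $\balance(x,y)$
alone recovers the guarantee $1/3+\delta$ of~\cite{dfm}. Working with
the sum of the regrets also avoids the dual weights between the two
players that have to be tracked in~\cite{lili}.

We do not claim that either of our bounds is tight. The step
$\balance$ appears wasteful: two equal regrets summing to $4/9$ would
give $2/9$ rather than $4/13$. It is natural to ask whether some
potential keeps the two regrets equal during the descent and still
admits an analysis as short as the one above.

\appendix

\section{A guarantee below $0.3$}
\label{app:refined}

The proof of Theorem~\ref{thm:main} loses a factor of two in both $D_1$
and $D_2$. We add a candidate that loses less in the larger shortfall
and more in the smaller one.

\begin{proof}[Proof of Theorem~\ref{thm:refined}]
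We may assume $\delta\le10^{-3}$. Then
\[
 \kappa:=\frac{44}{103}(1+\delta)^2\le\frac37,\qquad
 \frac{\kappa}{1+\kappa}\le\frac{44}{147}(1+\delta)^2
 \le\frac{44}{147}+\delta.
\]
It is enough to compute a profile satisfying the hypothesis of
Lemma~\ref{lem:balance} for this $\kappa$. Run
Algorithm~\ref{alg:main} and keep the notation of
Section~\ref{sec:analysis}. If $g(x,y)\le\frac{44}{103}(1+\delta)$, then
$(x,y)$ is such a profile. Otherwise Proposition~\ref{prop:main} gives
\begin{equation}
 D_1+D_2\le\frac{30}{103}(1+\delta).
 \label{eq:small-shortfall}
\end{equation}

By symmetry, assume $D_1\ge D_2$. Let $c=D_1/D_2$ if
$D_1<\frac73D_2$, and let $c=\frac73$ otherwise. In both cases
$1\le c\le\frac73$ and $cD_2\le D_1$. Define
\[
 p_k=\min\{k,\ c\,(2k-N)_+\},\qquad
 m=\frac1M\sum_kp_k,\qquad
 \hat x=\frac1{mM}\sum_kp_k\,x_k.
\]
The strategy $\hat x$ is computable in polynomial time. It satisfies
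$m\hat x\le X$ and $m\hat x\le c\,\theta\bar x$. Together with
$\theta\bar y\le Y$ and~\eqref{eq:shortfall}, this gives
\begin{equation}
 f_1(\hat x,\bar y)\le\frac{D_1}m,\qquad
 f_2(\hat x,\bar y)\le\frac{cD_2}m\le\frac{D_1}m.
 \label{eq:third-candidate}
\end{equation}

To bound $m$, write $p_k=N\varphi(k/N)$ with the nondecreasing function
$\varphi(s)=\min\{s,\ c\,(2s-1)_+\}$. On $[0,1]$, the region between the
graphs of $s$ and $\varphi(s)$ is a triangle with base $1/2$ and height
$c/(2c-1)$. Hence
\begin{equation}
 m\ge\frac{N^2}M\int_0^1\varphi(s)\,ds
  =\frac{2N}{N+1}\Bigl(\frac12-\frac{c}{4(2c-1)}\Bigr)
  \ge\frac1{1+\delta}\cdot\frac{3c-2}{4c-2}.
 \label{eq:mass}
\end{equation}

We also have
\begin{equation}
 \frac{4c-2}{3c-2}\Bigl(D_1+\frac37cD_2\Bigr)\le\frac{22}{15}(D_1+D_2).
 \label{eq:choice}
\end{equation}
For $c=\frac73$ this is an equality. Otherwise $D_1=cD_2>0$,
and~\eqref{eq:choice} reads $75c(4c-2)\le77(c+1)(3c-2)$. This is
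equivalent to $(3c-7)(23c-22)\le0$, which holds for $1\le c\le\frac73$.

The expression $\max\{f_1,f_2\}+\kappa\min\{f_1,f_2\}$ is nondecreasing
in both regrets, and $\kappa\le\frac37$.
By~\eqref{eq:small-shortfall}--\eqref{eq:choice}, its value at
$(\hat x,\bar y)$ is at most
\[
 \frac1m\Bigl(D_1+\frac37cD_2\Bigr)
 \le(1+\delta)\cdot\frac{22}{15}\cdot\frac{30}{103}(1+\delta)=\kappa.
\]
Thus Lemma~\ref{lem:balance} applies to $(\hat x,\bar y)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{nash}
John Nash.
\newblock Non-cooperative games.
\newblock \emph{Annals of Mathematics}, 54(2):286--295, 1951.

\bibitem{dgp}
Constantinos Daskalakis, Paul W. Goldberg, and Christos H. Papadimitriou.
\newblock The complexity of computing a Nash equilibrium.
\newblock \emph{SIAM Journal on Computing}, 39(1):195--259, 2009.

\bibitem{cdt}
Xi Chen, Xiaotie Deng, and Shang-Hua Teng.
\newblock Settling the complexity of computing two-player Nash equilibria.
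\newblock \emph{Journal of the ACM}, 56(3):14:1--14:57, 2009.

\bibitem{lmm}
Richard J. Lipton, Evangelos Markakis, and Aranyak Mehta.
\newblock Playing large games using simple strategies.
\newblock In \emph{Proceedings of the 4th ACM Conference on Electronic
Commerce}, pages 36--41, 2003.

\bibitem{rubinstein}
Aviad Rubinstein.
\newblock Settling the complexity of computing approximate two-player Nash
equilibria.
\newblock In \emph{Proceedings of the 57th IEEE Symposium on Foundations of
Computer Science}, pages 258--265, 2016.

\bibitem{kps}
Spyros C. Kontogiannis, Panagiota N. Panagopoulou, and Paul G. Spirakis.
\newblock Polynomial algorithms for approximating Nash equilibria of
bimatrix games.
\newblock \emph{Theoretical Computer Science}, 410(17):1599--1606, 2009.

\bibitem{dmpnote}
Constantinos Daskalakis, Aranyak Mehta, and Christos H. Papadimitriou.
\newblock A note on approximate Nash equilibria.
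\newblock \emph{Theoretical Computer Science}, 410(17):1581--1588, 2009.

\bibitem{dmp}
Constantinos Daskalakis, Aranyak Mehta, and Christos H. Papadimitriou.
\newblock Progress in approximate Nash equilibria.
\newblock In \emph{Proceedings of the 8th ACM Conference on Electronic
Commerce}, pages 355--358, 2007.

\bibitem{bbm}
Hartwig Bosse, Jaroslaw Byrka, and Evangelos Markakis.
\newblock New algorithms for approximate Nash equilibria in bimatrix games.
\newblock \emph{Theoretical Computer Science}, 411(1):164--173, 2010.

\bibitem{ts}
Haralampos Tsaknakis and Paul G. Spirakis.
\newblock An optimization approach for approximate Nash equilibria.
\newblock \emph{Internet Mathematics}, 5(4):365--382, 2008.

\bibitem{dfm}
Argyrios Deligkas, Michail Fasoulakis, and Evangelos Markakis.
\newblock A polynomial-time algorithm for 1/3-approximate Nash equilibria in
bimatrix games.
\newblock \emph{ACM Transactions on Algorithms}, 19(4):31:1--31:17, 2023.

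\bibitem{lili}
Dongchen Li and Hanyu Li.
\newblock A simple algorithm breaking the 1/3 barrier for approximate Nash
equilibria in bimatrix games.
\newblock arXiv:2610.05317, 2026.

\bibitem{sjf}
Ashkan Soleymani, Patrick Jaillet, and Gabriele Farina.
\newblock Breaking the 1/3 barrier for approximate Nash equilibria in
symmetric bimatrix games.
\newblock arXiv:2610.25524, 2026.

\bibitem{ms}
Olvi L. Mangasarian and H. Stone.
\newblock Two-person nonzero-sum games and quadratic programming.
\newblock \emph{Journal of Mathematical Analysis and Applications},
9(3):348--355, 1964.

\bibitem{konno}
Hiroshi Konno.
\newblock A cutting plane algorithm for solving bilinear programs.
\newblock \emph{Mathematical Programming}, 11:14--27, 1976.

\bibitem{kmsv}
Sanjeev Khanna, Rajeev Motwani, Madhu Sudan, and Umesh Vazirani.
\newblock On syntactic versus computational views of approximability.
\newblock \emph{SIAM Journal on Computing}, 28(1):164--191, 1998.

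\bibitem{fw}
Yuval Filmus and Justin Ward.
\newblock Monotone submodular maximization over a matroid via non-oblivious
local search.
\newblock \emph{SIAM Journal on Computing}, 43(2):514--542, 2014.

\bibitem{schrijver}
Alexander Schrijver.
\newblock \emph{Theory of Linear and Integer Programming}.
\newblock Wiley, 1986.

\end{thebibliography}
\end{document}
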